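\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem~\ref{classification}}
\newtheorem*{thmB}{Theorem~\ref{explicit}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\set}[2]{\{\,{#1}\mid{#2}\,\}}
\DeclareMathOperator{\CL}{CL}
\DeclareMathOperator{\CAT}{CAT}

\begin{document}

\title[Conjugator length functions of finitely presented groups]
{The conjugator length functions\\ of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to the usual equivalence, which functions are conjugator length functions of finitely presented groups. Every non-decreasing computable function occurs, so there is no gap between linear and quadratic. We also give explicit groups with solvable conjugacy problem and conjugator length $n^\alpha$, for every rational $\alpha>1$.
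\end{abstract}

\maketitle

\section{Introduction}

In a closed manifold of negative curvature, two freely homotopic loops are joined by a homotopy that moves the basepoint along a path of length at most linear in the lengths of the loops. The corresponding invariant of a finitely generated group $G$ is the \emph{conjugator length function} $\CL_G(n)$. It is the least bound on the length of a shortest conjugator between conjugate elements of total length at most $n$, and it is to the conjugacy problem what the Dehn function is to the word problem. Bridson, Riley and Sale \cite{BRS} survey the subject.

No Dehn function lies strictly between $n$ and $n^2$, while Brady and Bridson \cite{BB} showed that the exponents of Dehn functions are dense in $[2,\infty)$. Bridson and Riley \cite{BR} proved the same density statement for conjugator length functions of finitely presented groups. Gillis and Wagner \cite{GW1} then realized all sufficiently large time functions of $S$--machines, including $n^\alpha$ for every $\alpha\geq2$ that is computable in double exponential time. In \cite{GW2} they built finitely presented groups with quadratic conjugator length and unsolvable word problem. For groups that are only required to be finitely generated, the possible functions are described in \cite{GMO}. We consider the following question, whose second part is Problem~$1'$ of \cite{GW1}.

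\begin{ques}\label{q}
Which functions are conjugator length functions of finitely presented groups? In particular, is there one strictly between $n$ and $n^2$?
\end{ques}

Our main result answers both parts. Given a recursively enumerable set $R$ of pairs $(w,k)$, where $w$ is a binary string and $k\in\N$, put
$$f_R(n)\;=\;\max_{|w|\leq n}\ \min\set{k}{(w,k)\in R},$$
the maximum being over those $w$ which occur in $R$. It is nearly immediate that the conjugator length function of a finitely presented group has this form. This turns out to be the only restriction.

\begin{thmA}[paraphrased]
A function is equivalent to the conjugator length function of a finitely presented group if and only if it is equivalent to $f_R$ for some recursively enumerable set $R$.
\end{thmA}

Thus $n\log n$, $n\log\log n$ and all other non-decreasing computable functions occur, with no condition on the time needed to compute them (Corollary~\ref{computable}). Corollary~\ref{spectrum} identifies exactly the exponents $\alpha$ for which $n^\alpha$ occurs. They include all computable real numbers $\alpha\geq1$ and some non-computable ones. We also find that every finitely presented group embeds in one with at most linear conjugator length.

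The groups in Theorem~\ref{classification} have unsolvable word problem. However, there is no gap even among graphs of free abelian groups with cyclic edge groups.

\begin{thmB}[paraphrased]
For integers $p>q\geq2$ there is a multiple HNN extension of $\Z^{q+1}$ over cyclic subgroups which has solvable conjugacy problem and conjugator length function $n^\alpha$, where $\alpha=\log p/\log q$.
\end{thmB}

The construction for Theorem~\ref{explicit} starts from an idea that Brady and Tran \cite{BT1,BT2} used to produce new divergence functions. They take a base plane $\langle x,z\rangle\cong\Z^2$, attach a group which distorts the direction $z$, and add a stable letter $t$ with $t^{-1}xt=xz$. The distortion makes the discrepancy between $x^N$ and its conjugate cheap to cross, while homomorphisms show that the other directions stay undistorted. In \cite{BT2} the plane becomes a product of free groups, and the three directions become two diagonal subgroups and a skew-diagonal subgroup. We use this mechanism to produce short elements with long conjugators. Indeed, $x^N$ conjugates $t$ to $tz^{-N}$, and if $t$ commutes with $z$ then $t^N$ conjugates $x$ to $xz^N$. The first identity leads to Theorem~\ref{explicit} and the second appears in the proof of Theorem~\ref{classification}.

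The difficulty in Theorem~\ref{classification} is the upper bound. The set $R$ has to be written into the group by a Higman embedding, and such an embedding creates long conjugators of its own. We do not try to avoid them. Instead we distort the entire base group, Higman embedding included, until the length of each of its elements is at most linear in the Kolmogorov complexity of that element. A conjugator found by exhaustive search has small complexity, and so it is short. The distortion is supplied by a stable letter that carries a free group onto a diagonal copy of itself (Lemma~\ref{diagonal}). That lemma is a variant of the embedding of Higman, Neumann and Neumann \cite{HNN}, and prescribing lengths through a Higman embedding goes back to Ol'shanskii \cite{Ol}. The one deep result that we quote is the embedding theorem of Ol'shanskii and Sapir \cite{OS}.

Section~\ref{sec:def} gives definitions and states the technical result, Theorem~\ref{technical}. The groups are constructed in section~\ref{sec:groups} and their conjugator length is computed in section~\ref{sec:cl}. Section~\ref{sec:realize} contains the classification and the explicit examples.

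\section{Definitions and statement of the conjugator length results}
\label{sec:def}

\begin{conv}
For non-decreasing functions $f,g\colon\N\to[0,\infty)$ we write $f\preceq g$ if there is an integer $C$ with $f(n)\leq Cg(Cn+C)+Cn+C$ for all $n$. The functions are \emph{equivalent}, written $f\sim g$, if $f\preceq g$ and $g\preceq f$. The maximum of the empty set is $0$. The letter $C$ denotes a constant which may depend on the groups and algorithms under discussion, and which may change from line to line.
\end{conv}

\begin{defn}[Conjugator length]
Let $G$ be a group with a finite generating set and word length $|\cdot|$. A \emph{conjugator from $u$ to $v$} is an element $\gamma$ with $\gamma^{-1}u\gamma=v$. We define $\CL_G(n)$ to be the least number such that any two conjugate elements with $|u|+|v|\leq n$ have a conjugator of length at most $\CL_G(n)$. Changing the generating set yields an equivalent function.
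\end{defn}

\begin{defn}[The functions $f_R$]
Let $R\subseteq\{0,1\}^*\times\N$ be recursively enumerable (r.e.). Its \emph{domain} is its projection to $\{0,1\}^*$. For $w$ in the domain let $c_R(w)=\min\set{k}{(w,k)\in R}$, and let $f_R(n)$ be the maximum of $c_R(w)$ over all $w$ in the domain with $|w|\leq n$.
\end{defn}

We next recall plain Kolmogorov complexity; see \cite[Chapter~2]{LV}. Finite objects, such as words and tuples of words, are identified with natural numbers by fixed computable codings.

\begin{defn}[Complexity]
Fix an optimal partial computable surjection $\mathcal U\colon\{0,1\}^*\to\N$. The \emph{complexity} $K(m)$ is the least length of a string $p$ with $\mathcal U(p)=m$. We use only the following standard properties.
\begin{itemize}
\item[(K1)] If $\psi$ is partial computable, then $K(\psi(m))\leq K(m)+C$ whenever $\psi(m)$ is defined.
\item[(K2)] A word of length $n$ over a fixed finite alphabet has complexity at most $C(n+1)$.
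\item[(K3)] The set $\set{(m,n)}{K(m)<n}$ is r.e., and for each $n$ there are fewer than $2^n$ numbers $m$ with $K(m)<n$.
\end{itemize}
\end{defn}

A \emph{recursively presented} group is given by generators, finite in number or indexed by $\N$, and an r.e.\ set of relators. The equalities between words which hold in such a group can be enumerated, so an exhaustive search for a solution of an equation terminates whenever a solution exists. For an element $g$ of a recursively presented group $L$, let $K_L(g)$ be the least complexity of a word representing $g$.

\begin{defn}[Frattini embedding]
A monomorphism $L\to M$ is a \emph{Frattini embedding} if any two elements of $L$ whose images are conjugate in $M$ are conjugate in $L$. Inclusions of retracts are Frattini embeddings, and so are compositions of Frattini embeddings.
\end{defn}

\begin{thm}[Ol'shanskii--Sapir \cite{OS}]\label{OS}
Every finitely generated, recursively presented group has a Frattini embedding into a finitely presented group.
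\end{thm}

Here is the result that occupies the next two sections.

\begin{thm}\label{technical}
Let $j\colon\{1,2,\dots\}\to\N$ be a function such that $\set{(m,i)}{i\geq j(m)}$ is r.e., and put
$$P_j(n)\;=\;\max\set{2^{j(m)}}{m\geq1,\ K(m)\leq n}.$$
There are a finitely presented group $V$ containing a copy of every finitely presented group, a subgroup $E=\langle x,z\rangle\cong\Z^2$ of $V$, and a monomorphism $\iota\colon V\to V$, such that the finitely presented groups
\begin{align*}
G_1&=\langle\, V,s\mid s^{-1}vs=\iota(v)\ \ (v\in V)\,\rangle,\\
G_2&=\langle\, G_1,r,t\mid r^{-1}sr=z,\ \ t^{-1}xt=xz,\ \ t^{-1}zt=z\,\rangle
\end{align*}
satisfy $\CL_{G_2}\sim P_j$.
\end{thm}

\section{Algebraic and geometric properties of the groups $G_1$ and $G_2$}
\label{sec:groups}

We begin with two standard facts about trees \cite{Se}. Let $\Gamma$ be an HNN extension of a group $B$ with any number of stable letters. Let $o$ be the vertex of the Bass--Serre tree with stabilizer $B$. If $\tau$ is a stable letter or the inverse of one, its \emph{associated subgroup} is $B\cap\tau B\tau^{-1}$.

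\begin{lem}\label{chain}
Let $\gamma=g_0\tau_1g_1\cdots\tau_kg_k$ be a reduced expression, and suppose that $u$ and $\gamma^{-1}u\gamma$ lie in $B$. Then the elements obtained by conjugating $u$ successively by $g_0,\tau_1,g_1,\dots,g_k$ all lie in $B$. In particular, each $\tau_i$ is applied to an element of its associated subgroup.
\end{lem}

\begin{proof}
The element $u$ fixes $o$ and $\gamma o$. Hence it fixes the geodesic between them, whose vertices are the $\gamma'o$ for the initial segments $\gamma'$ of the expression.
\end{proof}

\begin{lem}\label{prefix}
Let $u$ and $v$ be words, in generators of $B$ and stable letters, which represent conjugate elements of $\Gamma$.
\begin{enumerate}
\item If they are elliptic, there are prefixes $u_1$ of $u$ and $v_1$ of $v$ such that $u_1^{-1}uu_1$ and $v_1^{-1}vv_1$ lie in $B$.
\item If they are hyperbolic, each $\langle u\rangle$--orbit of vertices on the axis of $u$ contains a vertex $u_1o$ with $u_1$ a prefix of $u$. For every such $u_1$ there is a conjugator from $u$ to $v$ of the form $u_1gv_1^{-1}$, where $g\in B$ and $v_1$ is a prefix of $v$.
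\end{enumerate}
\end{lem}

\begin{proof}
As $u_1$ runs over the prefixes of $u$, the vertices $u_1o$ trace a path from $o$ to $uo$, so they include all vertices of the geodesic $[o,uo]$. This geodesic contains a vertex fixed by $u$ in the elliptic case, and a fundamental domain for the axis in the hyperbolic case. This proves (1) and the first part of (2).

Let $\gamma$ be a conjugator from $u$ to $v$. Then $\gamma^{-1}u_1o$ is on the axis of $v$, so it equals $v^kv_1o$ for some integer $k$ and prefix $v_1$. Thus $g=u_1^{-1}\gamma v^kv_1$ lies in $B$, and $u_1gv_1^{-1}=\gamma v^k$ is a conjugator.
\end{proof}

The next lemma is the source of all the distortion in $G_2$. As in \cite{BT2}, it uses triangles in a direct product, two of whose sides lie in free subgroups identified by a stable letter. Here those two sides are short, and they force the third side to be short.

\begin{lem}\label{diagonal}
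Every recursively presented group $L$ has a Frattini embedding into a finitely generated, recursively presented group $W$ such that $|g|_W\leq4K_L(g)+4$ for all $g\in L$.
\end{lem}

\begin{proof}
Let $F$ be free on $a,b,d$. Regard a binary string $p$ as a positive word in $a,b$, and put $d_p=p^{-1}dp$. The $d_p$ are distinct members of a free basis for the normal closure of $d$. Let $D$ be the r.e.\ set of strings $p$ for which $\mathcal U(p)$ is a word in the generators of $L$, and let $g_p\in L$ be the element that this word represents.

The projection $F\times L\to F$ shows that each of the families $(d_p)_{p\in D}$ and $(d_pg_p)_{p\in D}$ freely generates a subgroup of $F\times L$ meeting $L$ trivially. So we may form the recursively presented HNN extension
$$W\;=\;\langle\, F\times L,\ y\mid y^{-1}d_py=d_pg_p\ \ (p\in D)\,\rangle.$$
No non-trivial element of the normal subgroup $L$ is conjugate in $F\times L$ into an associated subgroup. By Lemma~\ref{chain}, elements of $L$ which are conjugate in $W$ are conjugate in $F\times L$, and hence in $L$.

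Each $g\in L$ equals $g_p=d_p^{-1}y^{-1}d_py$ for some $p\in D$ of length $K_L(g)$. Therefore $a,b,d,y$ generate $W$, and $|g|_W\leq 2(2|p|+1)+2$.
\end{proof}

\begin{prop}\label{universal}
There is a finitely presented group $U$ with the following property. Every recursively presented group $L$ has a Frattini embedding $\theta\colon L\to U$ such that $|\theta(g)|_U\leq C(K_L(g)+1)$ for all $g\in L$, where $C$ depends on $L$.
\end{prop}

\begin{proof}
Let $L_\infty$ be the free product of the groups given by all finite presentations, listed effectively. By Lemma~\ref{diagonal} and Theorem~\ref{OS} it has a Frattini embedding into a finitely presented group $U$.

Given $L$, the same two results provide Frattini embeddings $L\to W\to Q$ with $Q$ finitely presented. As $Q$ is isomorphic to a free factor of $L_\infty$, we can let $\theta$ be the composition $L\to W\to Q\to L_\infty\to U$. The estimate holds because the homomorphism $W\to U$ between finitely generated groups is Lipschitz.
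\end{proof}

\begin{defn}[The groups]\label{groups}
Let $E$ be free abelian on $x,z$, and let $\varphi$ be the automorphism $x\mapsto xz$, $z\mapsto z$. Call $x^mz^N$ \emph{primitive of type $m$} if $m\geq1$ and $\gcd(m,N)=1$. Each element of $E-\langle z\rangle$ is a power of a unique such element, and we assign it the same \emph{type}. The automorphism $\varphi$ preserves types, and its orbits in $E-\langle z\rangle$ are infinite.

Let $L$ be the HNN extension of $E$ with a stable letter $y_{e,i}$ and a relation
$$y_{e,i}^{-1}\,e\,y_{e,i}\;=\;\varphi^{2^i}(e)$$
for each $m\geq 1$, each primitive $e$ of type $m$, and each $i\geq j(m)$. By the hypothesis on $j$, the group $L$ is recursively presented.

Let $V=U\times U$. We apply Proposition~\ref{universal} twice. First we identify $L$ with the image of a Frattini embedding into $1\times U$, so that $E\leq V$. Then we choose a Frattini embedding $\iota\colon V\to U\times1\leq V$ with
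\begin{equation}\label{eq:iota}
|\iota(v)|_V\;\leq\;C(K_V(v)+1)\qquad(v\in V).
\end{equation}
Define $G_1$ and $G_2$ as in Theorem~\ref{technical}. We regard $G_2$ as an HNN extension of $G_1$ with stable letters $r,t$ and associated subgroups $\langle s\rangle$, $\langle z\rangle$ and $E$. We generate $V$ by a finite set containing $x$ and $z$, and we generate $G_2$ by this set together with $s,r,t$. Let $\chi\colon G_2\to\Z$ be the exponent sum in $t$.
\end{defn}

The next lemma says that $\varphi$ permutes the $G_1$--conjugacy classes of elements of type $m$ in cycles of length exactly $2^{j(m)}$.

\begin{lem}\label{conj1}
Let $e,e'\in E$. If $e$ has type $m$, then $e$ and $e'$ are conjugate in $G_1$ if and only if $e'=\varphi^M(e)$ for some multiple $M$ of $2^{j(m)}$. If $e\in\langle z\rangle$, they are conjugate in $G_1$ if and only if $e'=e$.
\end{lem}

\begin{proof}
We first check the statement with $L$ in place of $G_1$. Since $E$ is abelian, Lemma~\ref{chain} shows that a conjugation in $L$ between elements of $E$ is a succession of conjugations by stable letters. No stable letter applies to a non-trivial power of $z$. A stable letter that applies to an element of type $m$ acts on it as $\varphi^{\pm2^i}$ with $i\geq j(m)$. Conversely, the letters with $i=j(m)$ conjugate each element of type $m$ to its image under $\varphi^{2^{j(m)}}$.

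It remains to show that $L\to G_1$ is a Frattini embedding. As $G_1$ is an ascending HNN extension, each of its elements has the form $s^khs^{-l}$ with $h\in V$ and $k,l\geq0$. Suppose that such an element is a conjugator from $u$ to $v$, where $u,v\in L-\{1\}$. Then $h^{-1}\iota^k(u)h=\iota^l(v)$. By symmetry we may assume $k\leq l$. Since $\iota\colon V\to V$ is a Frattini embedding, $u$ is conjugate in $V$ to $\iota^{l-k}(v)$. If $l>k$, the latter element lies in $U\times1$, whereas $u$ is a non-trivial element of $1\times U$. So $l=k$. Thus $u$ and $v$ are conjugate in $V$, and therefore in $L$.
\end{proof}

\begin{lem}\label{conj2}
Let $e,e'\in E$, and let $\gamma\in G_2$ be a conjugator from $e$ to $e'$.
\begin{enumerate}
\item If $e$ has type $m$, then $e'=\varphi^M(e)$ for a unique integer $M$, and $\chi(\gamma)\equiv M \pmod{2^{j(m)}}$.
\item If $e\in\langle z\rangle$, then $e'=e$.
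\end{enumerate}
\end{lem}

\begin{proof}
The exponent sum in $s$ is a homomorphism on $G_1$. So for $k\neq0$ the element $s^k$ is not conjugate in $G_1$ to an element of $E$ or to a different power of $s$. Write $\gamma$ in reduced form and apply Lemma~\ref{chain}.

For (1), we show by induction that $h=\gamma'^{-1}e\gamma'$ is conjugate in $G_1$ to $\varphi^{\chi(\gamma')}(e)$ for each initial segment $\gamma'$. Appending an element of $G_1$ to $\gamma'$ preserves this. Suppose that a stable letter comes next. By the inductive hypothesis, the remark above and Lemma~\ref{conj1}, the element $h$ lies in neither $\langle s\rangle$ nor $\langle z\rangle$. So the letter is $t^{\pm1}$ and $h\in E$. By Lemma~\ref{conj1} we have $h=\varphi^{N}(e)$ with $N\equiv\chi(\gamma')\pmod{2^{j(m)}}$. The next conjugate is $\varphi^{N\pm1}(e)$, which is conjugate in $G_1$ to $\varphi^{\chi(\gamma')\pm1}(e)$. This completes the induction. Now (1) follows from Lemma~\ref{conj1} on taking $\gamma'=\gamma$.

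For (2), let $e=z^k\neq1$. By Lemma~\ref{conj1} and the remark above, an element of an associated subgroup which is conjugate in $G_1$ to $z^k$ or $s^k$ is equal to $z^k$ or $s^k$. A stable letter takes it to $z^k$ or $s^k$ again. By induction $e'$ is conjugate in $G_1$ to one of these two elements, and so $e'=z^k$.
\end{proof}

The purpose of the letters $s$ and $r$ is to make the following lemma true.

\begin{lem}\label{short}
Every $g\in G_1$ satisfies $|g|_{G_2}\leq C(K_{G_2}(g)+1)$.
\end{lem}

\begin{proof}
For $v\in V$ we have $v=s\iota(v)s^{-1}$, so \eqref{eq:iota} gives
\begin{equation}\label{eq:V}
|v|_{G_2}\;\leq\;C(K_V(v)+1).
\end{equation}
Consider the algorithm which, given a word $w$ in the generators of $G_2$, searches for $k,l\geq0$ and a word $h$ in the generators of $V$ with $w=s^khs^{-l}$ in $G_2$. It halts when $w$ represents an element of $G_1$. Apply it to a word of least complexity representing $g$. By (K1), the words $z^k$, $h$ and $z^{-l}$ have complexity at most $K_{G_2}(g)+C$. Since
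$$g\;=\;(rz^kr^{-1})\,h\,(rz^{-l}r^{-1}),$$
three applications of \eqref{eq:V} finish the proof.
\end{proof}

\section{Conjugator length in $G_2$}
\label{sec:cl}

The group $V$ contains every finitely presented group by Proposition~\ref{universal}. So Theorem~\ref{technical} follows from Propositions~\ref{upper} and~\ref{lower} below.

\subsection{The upper bound}

We first find a conjugator with boundedly many factors from $G_1$, without estimating their lengths.

\begin{lem}\label{shape}
Let $u$ and $v$ be words of total length at most $n$ which are conjugate in $G_2$. There is a conjugator from $u$ to $v$ of the form
\begin{equation}\label{eq:shape}
u_1\,g_1\,r^{\epsilon}\,t^M\,g_2\,r^{-\epsilon'}g_3\,v_1^{-1},
\end{equation}
where $u_1,v_1$ are prefixes of $u,v$, the $g_i$ lie in $G_1$, $\epsilon,\epsilon'\in\{0,1\}$, and $0\leq M\leq P_j(Cn+C)$.
\end{lem}

\begin{proof}
Consider the splitting of $G_2$ with base group $G_1$. If $u$ is hyperbolic, Lemma~\ref{prefix}(2) gives such a conjugator with $M=0$. Otherwise choose prefixes so that $u'=u_1^{-1}uu_1$ and $v'=v_1^{-1}vv_1$ lie in $G_1$. If $u'$ and $v'$ are conjugate in $G_1$, we can again take $M=0$.

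If they are not, then by Lemma~\ref{chain} each is conjugate in $G_1$ into $\langle s\rangle$ or into $E$. Since $r^{-1}\langle s\rangle r\leq E$, there are $\alpha,\beta\in G_1\cup G_1r$ such that $e=\alpha^{-1}u'\alpha$ and $e'=\beta^{-1}v'\beta$ lie in $E$. If $e\in\langle z\rangle$, then $e'=e$ by Lemma~\ref{conj2}, and $u_1\alpha\beta^{-1}v_1^{-1}$ is a conjugator of the required form.

Suppose that $e$ has type $m$. By Lemma~\ref{conj2} we have $e'=\varphi^{N}(e)$ for some $N$. Let $M$ be the remainder of $N$ modulo $2^{j(m)}$. By Lemma~\ref{conj1} some $g_2\in G_1$ conjugates $t^{-M}et^M=\varphi^M(e)$ to $e'$. Hence $u_1\alpha t^Mg_2\beta^{-1}v_1^{-1}$ is a conjugator of the form \eqref{eq:shape}.

By Lemma~\ref{conj2}, every conjugate of $u$ that lies in $E$ has type $m$. So $m$ can be computed from the word $u$ by searching for such a conjugate. Properties (K1) and (K2) give $K(m)\leq Cn+C$, and therefore $M<2^{j(m)}\leq P_j(Cn+C)$.
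\end{proof}

\begin{prop}[Upper bound for $\CL_{G_2}$]\label{upper}
We have $\CL_{G_2}\preceq P_j$.
\end{prop}

\begin{proof}
Let $u,v,n$ and $M$ be as in Lemma~\ref{shape}. Consider the algorithm which, given the triple $(u,v,M)$, searches for prefixes $u_1,v_1$, exponents $\epsilon,\epsilon'$ and words $g_1,g_2,g_3$ in the generators of $G_1$ such that \eqref{eq:shape} is a conjugator from $u$ to $v$. It halts on our triple.

With $M$ written in unary, the triple is a word of length at most $n+M+2$ over a fixed alphabet. By (K1) and (K2), the words $g_i$ returned by the algorithm have complexity at most $C(n+M+1)$. By Lemma~\ref{short}, they represent elements of length at most $C(n+M+1)$ in $G_2$. The other factors of \eqref{eq:shape} have total length at most $n+M+2$. Since $M\leq P_j(Cn+C)$, the proposition follows.
\end{proof}

\subsection{The lower bound}

We need two short elements that are far apart on a cycle of length $2^{j(m)}$. Antipodal elements are not suitable, because $j(m)$ may have much larger complexity than $m$. Instead we go about a third of the way around, which can be done without knowing $j(m)$.

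\begin{prop}[Lower bound for $\CL_{G_2}$]\label{lower}
We have $P_j\preceq\CL_{G_2}$.
\end{prop}

\begin{proof}
Let $m\geq1$ and $K(m)\leq n$. Fix an enumeration of $\set{(m',i')}{i'\geq j(m')}$, and let $(m,i)$ be the first pair in it whose first coordinate is $m$. Put
$$M=\frac{4^i-1}{3},\qquad e=x^mz,\qquad e'=\varphi^M(e)=x^mz^{1+mM}.$$
Both words are computable from $m$. So $|e|+|e'|\leq Cn+C$ in $G_2$, by (K1) and Lemma~\ref{short}.

The element $e$ has type $m$, and $t^M$ is a conjugator from $e$ to $e'$. If $\gamma$ is any conjugator from $e$ to $e'$, then Lemma~\ref{conj2} gives
$$3\chi(\gamma)+1\;\equiv\;3M+1\;=\;4^i\;\equiv\;0\pmod{2^{j(m)}}.$$
The integer $3\chi(\gamma)+1$ is not zero, so $|\gamma|\geq|\chi(\gamma)|\geq(2^{j(m)}-1)/3$. Maximizing over $m$ yields $P_j(n)\leq3\CL_{G_2}(Cn+C)+1$.
\end{proof}

\section{Realizing conjugator length functions}
\label{sec:realize}

\subsection{The classification}

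We first compare the functions $P_j$ with the functions $f_R$. A long string $w$ may have small complexity, and we compensate by padding it with an incompressible string.

\begin{lem}\label{padding}
For every r.e.\ set $R\subseteq\{0,1\}^*\times\N$ there is a function $j$ as in Theorem~\ref{technical} with $P_j\sim f_R$.
\end{lem}

\begin{proof}
Fix a machine enumerating $R$. For $w$ in the domain of $R$, let $\sigma(w)$ be the step at which a pair $(w,k)$ first appears. Fix a computable bijection between positive integers $m$ and triples $(w,\rho,\sigma)$, where $w$ and $\rho$ are binary strings of equal length and $\sigma\in\N$. Call $m$ \emph{active} if $w$ is in the domain and $\sigma=\sigma(w)$. This is decidable, by running the machine for $\sigma$ steps. Define
$$j(m)=\begin{cases}\lceil\log_2(c_R(w)+1)\rceil&\text{if $m$ is active and $K(m)\geq|w|$,}\\ 0&\text{otherwise.}\end{cases}$$
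Then $i\geq j(m)$ exactly when $m$ is not active, or $K(m)<|w|$, or $(w,k)\in R$ for some $k<2^i$. This condition is r.e.\ by (K3).

If $K(m)\leq n$ and $j(m)>0$, then $|w|\leq n$ and $2^{j(m)}\leq 2c_R(w)+2$. Hence $P_j(n)\leq2f_R(n)+2$.

Conversely, let $w$ be in the domain, with $|w|\leq n$. There are $2^{|w|}$ active numbers with first coordinate $w$. By (K3) one of them, say $m$, has $K(m)\geq|w|$, and then $2^{j(m)}\geq c_R(w)$. This $m$ can be computed from the string $w\rho$, so $K(m)\leq Cn+C$ by (K1) and (K2). Hence $f_R(n)\leq P_j(Cn+C)$.
\end{proof}

\begin{thm}\label{classification}
The following are equivalent for a non-decreasing function $f\colon\N\to[0,\infty)$.
\begin{enumerate}
\item $f\sim\CL_G$ for some finitely presented group $G$.
\item $f\sim\CL_G$ for some finitely generated, recursively presented group $G$.
\item $f\sim f_R$ for some r.e.\ set $R\subseteq\{0,1\}^*\times\N$.
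\end{enumerate}
When these hold, the group in \textup{(1)} can be chosen to contain every finitely presented group.
\end{thm}

\begin{proof}
Clearly (1) implies (2). Assume (2). Encode the generators, their inverses and a separating symbol by distinct binary blocks of one length $\ell$. A pair of words $(u,v)$ then has a code $w$ of length $\ell(|u|+|v|+1)$. Let $R$ consist of the pairs $(w,k)$ such that some word of length $k$ is a conjugator from $u$ to $v$. This set is r.e., and $f_R(\ell(n+1))=\CL_G(n)$. So (3) holds.

Finally, Lemma~\ref{padding} and Theorem~\ref{technical} show that (3) implies (1), with $G=G_2\geq V$.
\end{proof}

\begin{cor}\label{computable}
Every non-decreasing computable function $f\colon\N\to\N$ is equivalent to the conjugator length function of a finitely presented group. Moreover, there is a finitely presented group with at most linear conjugator length which contains every finitely presented group.
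\end{cor}

\begin{proof}
Take $R=\set{(w,f(|w|))}{w\in\{0,1\}^*}$. For the second statement take $f(n)=n$.
\end{proof}

\subsection{Exponents}

Let us say that a real number $\alpha$ can be \emph{approximated with $h(k)$ guesses} if there is an algorithm which, on input $k\in\N$, prints a non-empty list of at most $h(k)$ rational numbers, the last of which is within $2^{-k}$ of $\alpha$. The algorithm need not halt, so one may never learn which guess is the last.

\begin{cor}\label{spectrum}
Let $\alpha\geq1$. Then $n^\alpha$ is equivalent to the conjugator length function of a finitely presented group if and only if, for some $c\in\N$, the number $\alpha$ can be approximated with $2^{2^{2^{k+c}}}$ guesses.
\end{cor}

\begin{proof}
Suppose that $\alpha$ can be so approximated. For each $n\geq 2^{2^c}$, let $k$ be the largest integer with $2^{2^{k+c}}\leq n$. On input $k$ there are at most $2^n$ guesses, and $n^{2^{-k}}\leq2^{2^{c+1}}$. List the strings of length $n$ as $w_1,\dots,w_{2^n}$. When the $i$th guess $q$ is printed, put $(w_i,\lfloor n^q\rfloor)$ into $R$, and if $i>1$ put in $(w_{i-1},0)$ as well. The largest value of $c_R$ on strings of length $n$ is then $\lfloor n^q\rfloor$ for the last guess $q$. This is within a constant factor of $n^\alpha$. So $f_R\sim n^\alpha$, and Theorem~\ref{classification} applies.

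For the converse we may assume that $\alpha>1$ and $f_R\sim n^\alpha$. Then there is $D\geq 1$ such that $n^\alpha/D\leq f_R(n)\leq Dn^\alpha<2^n$ for all large $n$. Choose $c\geq1$ so that this holds for $n\geq2^{2^c}$ and so that $1+\log_2D\leq2^c$. Given $k$, put $n=2^{2^{k+c}}$ and enumerate the pairs $(w,l)\in R$ with $|w|\leq n$ and $l<2^n$. After each new pair, let $R'$ be the set of pairs found so far and print
$$\frac{\lfloor\log_2\max\{1,f_{R'}(n)\}\rfloor}{\log_2n}.$$
There are at most $2^{2n+1}\leq2^{n^2}=2^{2^{2^{k+c+1}}}$ guesses. At the last one $f_{R'}(n)=f_R(n)$, so its error is at most $(1+\log_2D)/2^{k+c}\leq2^{-k}$.
\end{proof}

\begin{rem}
A computable real number needs one guess. The limit of a bounded, monotone, computable sequence of rationals needs $O(2^k)$ guesses, and such a limit need not be computable.
\end{rem}

\subsection{Examples with solvable conjugacy problem}

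Fix integers $p>q\geq2$, and put $\alpha=\log p/\log q$ and $\beta=1/\alpha$. Let $A$ be free abelian on $a_1,\dots,a_q,x$, let $z=a_1\cdots a_q$, and define
$$T_{p,q}\;=\;\langle\, A,s_1,\dots,s_q,t\mid s_i^{-1}a_i^{\,p}s_i=z\ \ (1\leq i\leq q),\ \ t^{-1}xt=xz\,\rangle.$$
The $a_i$ and $s_i$ generate a snowflake group of the kind introduced in \cite{BB,BBFS}, which distorts $z$. The last relation is that of Brady and Tran. When convenient we write $A$ additively, and $\|\cdot\|$ is its $\ell^1$--norm. The vectors in
$$\Pi\;=\;\{pa_1,\dots,pa_q,\ z,\ x,\ x+z\}$$
are pairwise linearly independent. Each associated subgroup is generated by a member of $\Pi$, and the stable letter takes this generator to another member of $\Pi$.

\begin{lem}\label{distortion}
In $T_{p,q}$ we have $|z^{p^k}|\leq Cq^k$ for all $k\geq0$, and $\|g\|\leq C|g|^\alpha$ for all $g\in A$.
\end{lem}

\begin{proof}
The identity $z^{pN}=\prod_is_iz^Ns_i^{-1}$ gives $|z^{pN}|+4\leq q(|z^N|+4)$, and the first estimate follows. For the second, define $\Phi$ on $A\otimes\R$ by
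$$\Phi(g)\;=\;\min\Bigl\{\,\sum_{\pi\in\Pi}|\lambda_\pi|^\beta\ \Bigm|\ g=\sum_{\pi\in\Pi}\lambda_\pi\pi,\ \lambda_\pi\in\R\,\Bigr\}.$$
As $0<\beta<1$, the function $\Phi$ is subadditive. Also $\Phi(\lambda g)=|\lambda|^\beta\Phi(g)$ and $\|g\|\leq C\Phi(g)^\alpha$. It therefore suffices to prove $\Phi(g)\leq|g|$.

We claim that $\Phi(\pi)=1$ for $\pi\in\Pi$. In a minimizing expression, the vectors with non-zero coefficients are linearly independent. Otherwise we could vary those coefficients in both directions along a linear relation, and the sum would be a strictly concave function of the parameter near the supposed minimum. So a minimizing expression for $\pi$ is either $\pi$ itself or is obtained by solving for $\pi$ in a linear relation of minimal support. Up to scale, these relations are
$$\sum_i(pa_i)-p\cdot z=0,\qquad x+z-(x+z)=0,\qquad\sum_i(pa_i)+p\cdot x-p\cdot(x+z)=0.$$
Solving the first for $z$ gives the value $qp^{-\beta}=1$. In every other case some coefficient has absolute value at least $1$. This proves the claim. In particular $\Phi\leq1$ on the generators of $A$.

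We now show by induction on length that $\Phi(g)\leq|w|$ for every word $w$ representing $g\in A$. If a proper non-empty prefix of $w$ represents an element of $A$, we use subadditivity. If not, then either $|w|\leq1$, or the path of $w$ in the Bass--Serre tree leaves $o$ with its first letter and first returns with its last, necessarily through the same edge. In that case $w=\tau^{-1}w'\tau$, where $w'$ represents $N\pi$ and $g=N\pi'$ for some $\pi,\pi'\in\Pi$ and $N\in\Z$. Hence $\Phi(g)=|N|^\beta=\Phi(N\pi)\leq|w'|$.
\end{proof}

\begin{thm}\label{explicit}
The group $T_{p,q}$ has solvable word and conjugacy problems, and $\CL_{T_{p,q}}(n)\sim n^\alpha$. Every rational number $\alpha>1$ arises in this way.
\end{thm}

\begin{proof}
\emph{The upper bound.} Let $u$ and $v$ be conjugate words of total length at most $n$. For prefixes as in Lemma~\ref{prefix}, the elements $u'=u_1^{-1}uu_1$ and $v'=v_1^{-1}vv_1$ are represented by cyclic permutations of $u$ and $v$. It is enough to find a short conjugator from $u'$ to $v'$.

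Suppose first that $u',v'\in A$ and $u'\neq v'$. By Lemma~\ref{chain} we have $u'=N\pi$ and $v'=N\pi'$ with $\pi,\pi'\in\Pi$, and a sequence of stable letters leads from $\pi$ to $\pi'$ through members of $\Pi$. A shortest such sequence is a conjugator of length less than $|\Pi|$. The same lemma shows that an element of $A$ which is conjugate to a member of $\Pi$ belongs to $\Pi$.

Now suppose that $u$ is hyperbolic. If its axis has a vertex at which the two edges of the axis have different stabilizers, choose $u_1o$ to be such a vertex. By Lemma~\ref{prefix}(2) we have $v'=g^{-1}u'g$ for some $g\in A$. Removing pinches from the two words gives reduced expressions
$$u'=h_0\tau_1\cdots\tau_kh_k,\qquad v'=h'_0\tau_1\cdots\tau_kh'_k$$
with the same stable letters. Each $h_i$ and $h_i'$ is represented by a subword, so it has norm at most $Cn^\alpha$ by Lemma~\ref{distortion}. Let $\pi,\pi'\in\Pi$ generate the associated subgroups of $\tau_1$ and $\tau_k^{-1}$. Since $A$ is abelian, these subgroups are the stabilizers of the two edges at $o$ on the axis of $u'$. Comparing the first and last syllables of $g^{-1}u'g$ and $v'$ gives
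$$g\in h_0-h_0'+\Z\pi,\qquad g\in h_k'-h_k+\Z\pi'.$$
If $\pi\neq\pi'$, these vectors are linearly independent, so $|g|\leq\|g\|\leq Cn^\alpha$. If $\pi=\pi'$, then by the choice of $u_1$ every edge on the axis of $u'$ has stabilizer $\Z\pi$. So $u'$ normalizes $\Z\pi$, and it centralizes $\pi$ because $-\pi\notin\Pi$. We may then replace $g$ by $h_0-h_0'$, which has length at most $n$. Thus $\CL_{T_{p,q}}(n)\preceq n^\alpha$.

\smallskip
\noindent\emph{The lower bound.} The axis of $t$ has vertices $t^ko$. Hence the centralizer of $t$ is generated by $t$ and those $g\in A$ with $t^{-1}gt=g$. Such a $g$ has the form $x^N$ with $x^N=x^Nz^N$, so it is trivial. Since $x^{-N}tx^N=tz^{-N}$, it follows that the conjugators from $t$ to $tz^{-N}$ are exactly the elements $t^kx^N$. The exponent sum in $x$ is a homomorphism $T_{p,q}\to\Z$, so they all have length at least $|N|$. Taking $N=p^k$ and using Lemma~\ref{distortion}, we obtain $\CL_{T_{p,q}}(Cq^k)\geq p^k=(q^k)^\alpha$ for all $k$. Hence $n^\alpha\preceq\CL_{T_{p,q}}(n)$.

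\smallskip
Britton's lemma solves the word problem, and the polynomial bound on conjugators then solves the conjugacy problem. The exponent $a/b>1$ is obtained from $p=2^a$ and $q=2^b$.
\end{proof}

\begin{rem}
The proof of Theorem~\ref{classification} relies on the universal group $U$. It does not decide whether every non-decreasing computable function is realized by a finitely presented group with solvable word problem.
\end{rem}

\end{document}
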